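\documentclass{amsart}
\usepackage{amssymb}

\let\iso\cong
\let\sma\wedge
\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bE}{{\mathbb{E}}}
\newcommand{\bF}{{\mathbb{F}}}
\newcommand{\bG}{{\mathbb{G}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\bS}{{\mathbb{S}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\CP}{{\mathbb{C}P}}
\newcommand{\aD}{{\mathcal{D}}}
\newcommand{\aF}{{\mathcal{F}}}
\newcommand{\aK}{{\mathcal{K}}}
\newcommand{\aU}{{\mathcal{U}}}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\gr}{gr}
\newcommand{\term}[1]{\textit{#1}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
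\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notn}[equation]{Notation}
\newtheorem{cons}[equation]{Construction}
\newtheorem*{ql}{Question}

\begin{document}

\title[The Galois closure of the telescopic sphere]
{The telescope conjecture holds over the Galois closure of the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that at every odd prime and every height $n$, the Lubin-Tate
spectrum is a colimit of finite Galois extensions of the $T(n)$-local
sphere.  The failure of the telescope conjecture is therefore exactly
a failure of Galois hyperdescent.  It follows that the layers of the
telescopic and chromatic forms of Waldhausen's tower in algebraic
$K$-theory agree in the colimit over Galois extensions.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The stable category at a prime $p$ has two filtrations by height, one
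by the finite localizations $L^{f}_{n}$ and one by the chromatic
localizations $L_{n}$.  Their layers are the $T(n)$-local and the
$K(n)$-local categories.  The second filtration is accessible through
Galois descent.  Let $E$ be the Lubin-Tate spectrum of the Honda
formal group over $\bF_{p^{n}}$, and let $\bG$ be the extended Morava
stabilizer group.  By work of Devinatz-Hopkins~\cite{DH} and
Rognes~\cite[5.4.4]{Rognes}, $E$ is the $K(n)$-local colimit of the
$\bG/U$-Galois extensions $L_{K(n)}\bS\to E^{hU}$, for $U$ running
over the open normal subgroups of $\bG$.  The first filtration is the
one that algebraic $K$-theory sees: it appears in Waldhausen's
localization tower~\cite{Waldhausen}, in the redshift conjectures, and
in the purity theorem of Land-Mathew-Meier-Tamme~\cite{LMMT} and
Clausen-Mathew-Naumann-Noel~\cite{CMNN}.

Ravenel's telescope conjecture~\cite[10.5]{Ravenel-Periodic} predicted
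that the two filtrations coincide, and
Burklund-Hahn-Levy-Schlank~\cite{BHLS} disproved it for all $n\geq 2$.
Blumberg-Mandell-Yuan~\cite[\S1]{BMY} describe the effect on the study
of $K(\bS)$.  The Quillen-Lichtenbaum question for ring spectra has a
telescopic form and a chromatic form, Waldhausen's convergence
conjecture has one form for the tower $K(L^{f}_{n}\bS)$ and another
for the tower $K(L_{n}\bS)$, and there is no evident way to pass
between them.  The purpose of this paper is to identify the difference
between the two filtrations.

The counterexample in~\cite{BHLS} suggests where to look.
Carmeli-Schlank-Yanovski~\cite{CSY} lifted the abelian Galois
extensions of $L_{K(n)}\bS$ to $L_{T(n)}\bS$, and the argument
in~\cite{BHLS} shows that descent fails for the colimit of the
resulting cyclotomic tower.  It says nothing about whether the
telescope conjecture also fails for reasons that Galois theory cannot
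see.

\begin{ql}
Does the $T(n)$-local sphere become $K(n)$-local in the colimit over
its finite Galois extensions?
\end{ql}

Our main theorem answers this at all heights and all odd primes.

\begin{thm}\label{main:galois}
Let $p$ be odd and $n\geq 1$.  The extensions $L_{K(n)}\bS\to E^{hU}$
are the $K(n)$-localizations of a compatible system of faithful
$T(n)$-local $\bG/U$-Galois extensions $L_{T(n)}\bS\to S_{U}$, and the
map of $\bE_{\infty}$ ring spectra
\[
L_{T(n)}\hocolim_{U}S_{U}\to E
\]
is a weak equivalence.  In particular, for every finite spectrum $V$
of type $n$,
\[
\colim_{U}\pi_{*}(S_{U}\sma V)\iso E_{*}V.
\]
\end{thm}

The content of the theorem is the identification of the colimit.  We
understand that the existence of the lifts $S_{U}$ has been announced
by Burklund-Clausen-Levy; we include a proof since we need it.  The
identification is a special case of the following criterion for a ring
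spectrum to satisfy the telescope conjecture.

\begin{thm}\label{main:rings}
Let $p$ be odd and let $R$ be a homotopy commutative ring spectrum.
If there is a map of ring spectra $E\to L_{K(n)}R$, then
$L_{T(n)}R\to L_{K(n)}R$ is a weak equivalence.
\end{thm}

Theorem~\ref{main:galois} expresses $K(n)$-localization as an
interchange of a colimit and a limit.

\begin{cor}\label{main:hyper}
Let $p$ be odd.  For every $T(n)$-local spectrum $Z$, the localization
map $Z\to L_{K(n)}Z$ is equivalent to the canonical map
\[
\hocolim_{U}\Tot(S_{U}^{\sma \bullet+1}\sma Z)\to
\Tot\hocolim_{U}(S_{U}^{\sma \bullet+1}\sma Z),
\]
where smash products and colimits are formed $T(n)$-locally.
\end{cor}

In the language of Clausen-Mathew~\cite{CM}, a $T(n)$-local spectrum
is $K(n)$-local precisely when it satisfies hyperdescent for the Morava
stabilizer group.

We now return to $K$-theory.  For a $T(n)$-local $\bE_{\infty}$ ring
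spectrum $R$, write $K^{(n)}(R)$ for the nonconnective $K$-theory of
the compact objects in the category of $T(n)$-local $R$-modules.  Then
$K^{(n)}(L_{T(n)}\bS)$ and $K^{(n)}(L_{K(n)}\bS)$ are the fibers of
\[
K(L^{f}_{n}\bS)\to K(L^{f}_{n-1}\bS)\qquad\text{and}\qquad
K(L_{n}\bS)\to K(L_{n-1}\bS),
\]
the layers of the two forms of Waldhausen's tower.

\begin{cor}\label{main:K}
Let $p$ be odd.  The maps
\[
\hocolim_{U}K^{(n)}(S_{U})\to \hocolim_{U}K^{(n)}(E^{hU})\to K^{(n)}(E)
\]
are weak equivalences, and $\hocolim_{U}K(S_{U})\to K(E)$ is a
$T(n+1)$-equivalence.
\end{cor}

These results compare the two towers.  They do not decide Waldhausen's
convergence conjecture or the telescopic convergence of $\bS$, and we
do not treat the prime $2$.

The proof of Theorem~\ref{main:rings} passes from $\bS$ to $MU$, where
the telescope conjecture is true, through Ravenel's Thom spectra
$X(m)$, as does the proof of the nilpotence theorem by
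Devinatz-Hopkins-Smith~\cite{DHS}.  We need two new facts about these
spectra.  The first is that no finite stage loses telescopic
information.

\begin{thm}\label{main:nil}
Let $p$ be odd and let $T$ be the telescope of a finite spectrum of
type $n$.  For every $m<\infty$, $T$ lies in the thick tensor ideal
generated by $T\sma X(m)$.  In particular, $T(n)\sma X(m)$ and $T(n)$
have the same Bousfield class.
\end{thm}

By~\cite{BHLS}, this is false for $m=\infty$ when $n\geq 2$.  The
second fact, on which the first depends, concerns the $p$-series.  Let
$a_{j}\in \pi_{*}MU$ be the coefficient of $x^{jp^{n}}$ in $[p](x)$,
so that $a_{p^{k}}$ is a choice of $v_{n+k}$.  For reasons of
connectivity, $v_{1},\dotsc,v_{k}$ come from $\pi_{*}X(p^{k+1}-1)$.
We show that after killing $I_{n}=(p,v_{1},\dotsc,v_{n-1})$, so do the
next $n$ generators.

\begin{thm}\label{main:pseries}
Let $p$ be odd.  For all sufficiently large $k$, the elements
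$a_{1},\dotsc,a_{p^{k}}$ lie in the image of
\[
\pi_{*}(X(p^{k+1}-1)/I_{n})\to \pi_{*}(MU/I_{n}).
\]
\end{thm}

The closest precedent we know is the family $v_{n+1},\dotsc,v_{2n}$ in
the work of Mahowald-Ravenel-Shick~\cite{MRS} on the spectrum $y(n)$.
The number $n$ of new generators is exactly what we need.  Modulo
$I_{n}$ we have
\[
\eta_{R}(v_{n+k})=v_{n+k}+v_{n}t_{k}^{p^{n}}-v_{n}^{p^{k}}t_{k}+\dotsb,
\]
an \'etale equation for $t_{k}$, and $t_{k}$ is the last of the
$t_{i}$ that occurs in the homology of $X(p^{k+1}-1)$.  For $R$ as in
Theorem~\ref{main:rings}, we solve this equation in homotopy and use
the solution to split each stage of the tower off the next.

Section~\ref{sec:basic} reviews the spectra $X(m)$.  We prove
Theorem~\ref{main:pseries} in Section~\ref{sec:pseries}, using a
splitting of symmetric products from Section~\ref{sec:tools}.
Sections~\ref{sec:nil}, \ref{sec:rings}, and~\ref{sec:galois} prove
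Theorems~\ref{main:nil}, \ref{main:rings}, and~\ref{main:galois}, in
that order.

\subsection*{Conventions}
We fix an odd prime $p$ and a height $n\geq 1$, and write $q=p^{n}$.
Spectra are $p$-local, $H_{*}$ is mod $p$ homology, and comodules are
over the dual Steenrod algebra.  Ring spectra are monoids in the
stable category unless an $\bE_{k}$ structure is specified.  A
\term{telescope} is a spectrum $T=L^{f}_{n}V$ with $V$ finite of type
$n$.  We use freely that $T\sma Z$ is $T(n)$-local for every $Z$, that
$L_{n}$ is smashing, that $T\sma MU$ is $L_{n}$-local, and that
$L_{n}\bS$ lies in the thick tensor ideal generated by $E$
(see~\cite{Ravenel-Book}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic properties of $X(m)$ and its quotients}\label{sec:basic}

In this section, we fix notation and record some elementary facts.
The spectrum $X(m)$ is the Thom spectrum of the double loop map
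$\Omega SU(m)\to \Omega SU\simeq BU$.  These form a sequence of
$\bE_{2}$ ring spectra with colimit $X(\infty)=MU$, so their module
categories are monoidal, as are the base change functors.  The
following is standard~\cite[\S1]{DHS}.

\begin{prop}\label{prop:Xm}
The fiber of $X(m)\to MU$ is $(2m-1)$-connective, and the complex
orientation lifts to a reduced class $x\in X(m)^{2}(\CP^{m})$.  If $B$
is a homotopy commutative ring spectrum with a ring map from $X(m)$,
then
\[
\pi_{*}(B\sma X(m))\iso \pi_{*}B[b_{1},\dotsc,b_{m-1}],
\]
where the series $b(x)=x+b_{1}x^{2}+\dotsb$ expresses the orientation
from $X(m)$ in terms of the one from $B$.
\end{prop}

\begin{notn}
Let $v_{0}=p$ and let $v_{i}\in\pi_{*}MU$ be the images of the
Hazewinkel generators.  For $j+1$ not a power of $p$, let
$z_{j}\in\pi_{2j}MU$ be a polynomial generator that maps to zero in
$\pi_{*}BP$.  For $2q\leq m\leq\infty$, let
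\[
Y(m)=X(m)/I_{n}=X(m)/v_{0}\sma_{X(m)}\dotsb\sma_{X(m)}X(m)/v_{n-1},
\]
and write $P=Y(\infty)=MU/I_{n}$.
\end{notn}

The Hurewicz image of $z_{j}$ is a unit times $b_{j}$ plus a
polynomial in $b_{1},\dotsc,b_{j-1}$.  Over $\pi_{*}P$ we have
$[p](x)=\sum_{j\geq 1} a_{j}x^{qj}$.

Since $p$ is odd, $P$ is a commutative monoid in the derived category
of $MU$-modules~\cite[2.6]{Strickland}.  The $X(m)$-module
$Y(m)\sma_{X(m)}Y(m)$ has cells in dimensions at most $2q$, and the
fiber of $Y(m)\to P$ is $(2m-1)$-connective.  The product therefore
lifts uniquely to a unital pairing
\[
\mu\colon Y(m)\sma_{X(m)}Y(m)\to Y(m),
\]
compatibly in $m$.  For a ring spectrum $B$, an element
$c\in\pi_{*}(B\sma Y(m))$ then defines by left multiplication a
self-map of the $X(m)$-module $B\sma Y(m)$.  If $c$ comes from
$\pi_{*}(B\sma X(m))$, this is the action of that element through the
module structure.

Let $F$ be the $q$-skeleton of a minimal cell structure on
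$H\bF_{p}$.  The unit of $P$ factors through the summand
$P(n)=BP/I_{n}$, and the fiber of $P(n)\to H\bF_{p}$ is
$(2q-2)$-connective.  This gives a unital map $F\to P$, which lifts to
a unital map $F\to Y(m)$.  The Milnor generators
$1,\tau_{0},\dotsc,\tau_{n-1}$ span a subcomodule of $H_{*}F$.  Let
$\Lambda=E(\tau_{0},\dotsc,\tau_{n-1})$ be the subcomodule algebra of
the dual Steenrod algebra that they generate.

\begin{prop}\label{prop:HY}
There is a multiplicative isomorphism of comodules
$H_{*}X(m)\otimes\Lambda\iso H_{*}Y(m)$.  In particular, $Q_{n}$ acts
trivially on $H_{*}Y(m)$.
\end{prop}

\begin{proof}
The $v_{i}$ have trivial Hurewicz image, so $H_{*}Y(m)$ is free over
$H_{*}X(m)$ with the Poincar\'e series of the left side.  It embeds
multiplicatively in the commutative algebra $H_{*}P$, so $F\to Y(m)$
induces a map as in the statement.  A nonzero kernel would contain a
nonzero element killed by $Q_{0},\dotsc,Q_{n-1}$.  Such elements lie in
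$H_{*}X(m)\otimes 1$, on which the map is injective.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tools for constructing cycles in symmetric products}
\label{sec:tools}

Let $\beta_{N}\in MU_{2N}(\CP^{N})$ be dual to $x^{N}$.  The
coefficient of $x^{N}$ in $[p](x)$ is the value of $x$ on
$[p]_{*}\beta_{N}$, but for $N>m$ the class $\beta_{N}$ is usually not
defined over $X(m)$.  In this section, we show that it becomes so
after we partially divide out the translation action of $\CP^{\infty}$
on itself.  Throughout the section we fix $M\geq 2$ and write
$X=X(M-1)$.

Let $D^{3}=S^{2}\sma[0,1]$ be the reduced cone on $S^{2}$ and let
$C=SP(D^{3})$ be its infinite symmetric product, a contractible space.
A point of $C$ has \term{type} $(i,e)$ if, counting multiplicity, it
has $i$ points in $S^{2}-\{*\}$ and $e$ points in $D^{3}-S^{2}$.  Let
$C_{w}\subset C$ be the finite subcomplex where $i+Me\leq w$.  Then
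$C_{w}$ contains $SP^{w}(S^{2})=\CP^{w}$, with equality for $w<M$.

\begin{thm}\label{thm:cycle}
For every $N$, the image of $\beta_{N}$ in $MU_{2N}(C_{N})$ lifts to
$X_{2N}(C_{N})$.
\end{thm}

We prove this by splitting $X\sma C_{N+}$.  Collapsing the complement
of $r$ little squares gives a map $S^{2}\to\bigvee_{r}S^{2}$, and so a
map $C\to SP(\bigvee_{r}D^{3})=C^{r}$.  These maps make $C$ a coalgebra
over the little squares operad, and they do not increase the total
value of $i+Me$.  Writing $D$ for Spanier-Whitehead duality, we get a
decreasingly filtered $\bE_{2}$ ring spectrum $DC$ with
\[
\fil^{w}DC=D(C/C_{w-1}),\qquad DC/\fil^{w+1}DC=D(C_{w+}).
\]
Its associated graded is dual to the bigraded coalgebra with
\[
G_{i,e}=\bigl((S^{2})^{\sma i}/\Sigma_{i}\bigr)\sma
\bigl((S^{3})^{\sma e}/\Sigma_{e}\bigr)
\]
in filtration $i+Me$, which is the smash product of the coalgebras
$G_{*,0}$ and $G_{0,*}$.  We compare $DC$ with a universal example.

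\begin{cons}\label{cons:U}
Let $\aF$ be the free filtered $\bE_{2}$ ring spectrum on a class $y$
of degree $-3$ and filtration $M$.  Form an $\aF$-module by attaching
to $\aF$ a free cell $x$, of degree $-2$ and filtration $1$, along the
image of $y$ in $\fil^{1}\aF$.  Let $\aU$ be the free $\bE_{1}$
algebra in $\aF$-modules on this unital module.  Giving $x$ and $y$
grade $1$ splits $\aU$ as a wedge of filtered spectra $\aU(j)$,
$j\geq 0$.  Since $M\geq 2$, the attaching map is trivial on the
associated graded, and so
\[
\gr\aU\simeq\bigvee_{i\geq 0}\gr\aF\cdot x^{i}.
\]
Thus $\gr\aU(j)$ is the wedge over $i+e=j$ of the finite spectra
$\aF_{e}\cdot x^{i}$ in filtration $i+Me$, where $\aF_{e}$ is the
$e$th $\bE_{2}$ extended power of $S^{-3}$.

Suppose that $A$ is a filtered $\bE_{2}$ ring spectrum with a class
$x\in\pi_{-2}(\fil^{1}A/\fil^{M}A)$.  The boundary
$\partial x\in\pi_{-3}\fil^{M}A$ defines an $\bE_{2}$ map $\aF\to A$,
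and its null homotopy in $\fil^{1}A$ extends this to a map of
$\aF$-algebras $\aU\to A$, natural in $(A,x)$.  The map on associated
gradeds is determined by the images of $x$ in $\gr^{1}A$ and of
$\partial x$ in $\gr^{M}A$.  If $x$ lifts to $\fil^{1}A$, then the map
factors through $\bS\sma_{\aF}\aU$, which is the free $\bE_{1}$ ring
spectrum $\bS[x]$.
\end{cons}

\begin{lem}\label{lem:acyclic}
For $j>0$, the underlying spectrum of $\aU(j)$ is trivial.
\end{lem}

\begin{proof}
Forget the filtrations.  The base change of the augmentation
$\aU\to\bS$ along $\aF\to\bS$ is the map of $\bE_{1}$ ring spectra
$\bS[x]\to\bS\sma_{\aF}\bS$ that sends $x$ to the suspension of $y$.
This is a weak equivalence, since the bar construction of a free
$\bE_{2}$ algebra is the free $\bE_{1}$ algebra on the suspension of
the generators (see~\cite[\S13]{GKRW}).  The augmentation ideal of
$\aF$ has positive grade, so induction on the grade shows that
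$\aU\to\bS$ is a weak equivalence.
\end{proof}

\begin{lem}\label{lem:gr}
The classes dual to $G_{1,0}=S^{2}$ and $G_{0,1}=S^{3}$ determine a
weak equivalence $\gr\aU\to\gr DC$.
\end{lem}

\begin{proof}
The spaces $SP^{j}(D^{3})/SP^{j-1}(D^{3})$ form a graded coalgebra,
which we again filter by $i+Me$.  Its dual $A$ is a graded filtered
$\bE_{2}$ ring spectrum with $\gr A=\gr DC$, and the underlying
spectrum of $A(j)$ is trivial for $j>0$.  Construction~\ref{cons:U},
applied to the class dual to $S^{2}$, gives a graded map $\aU\to A$
inducing the map in the statement.  Let
$\phi_{i,e}\colon\aF_{e}\cdot x^{i}\to DG_{i,e}$ be its components.

Since $H^{*}(\CP^{\infty};\bZ)$ is polynomial, $x^{i}$ generates
$DG_{i,0}=S^{-2i}$.  Multiplication by $x^{i}$ therefore identifies
$\phi_{i,e}$ with a suspension of $\phi_{0,e}$.  The map $\phi_{0,0}$
is the identity of $\bS$.  Let $j>0$ and assume that $\phi_{0,e}$ is a
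weak equivalence for $e<j$.  Then $\aU(j)\to A(j)$ is a map of finitely
filtered spectra that is a weak equivalence on underlying spectra, by
Lemma~\ref{lem:acyclic}, and on every graded piece other than
$\phi_{0,j}$.  It follows that $\phi_{0,j}$ is a weak equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
For $A=X\sma DC$, the group $\pi_{-2}(\fil^{1}A/\fil^{M}A)$ is the
reduced cohomology group $\widetilde X^{2}(\CP^{M-1})$.  The
orientation $x$ then gives a map of filtered $X$-modules
\[
X\sma\aU\to X\sma DC.
\]
The image of $\partial x$ in $\gr^{M}A=X\sma(DG_{0,1}\vee DG_{M,0})$
has first component the class dual to $S^{3}$.  Its second component
lies in $\pi_{2M-3}X$ and so vanishes in $\pi_{*}MU$.  By
Lemma~\ref{lem:gr}, the map becomes a weak equivalence on associated
gradeds after base change to $MU$.  That base change is conservative on
bounded below modules, so we get a weak equivalence
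\begin{equation}\label{eq:split}
X\sma\bigvee_{j\leq N}\aU(j)/\fil^{N+1}\aU(j)\simeq X\sma D(C_{N+}).
\end{equation}
The summand for $j=N$ is $\Sigma^{-2N}X$, generated by $x^{N}$.
Projection onto it is an $X$-module map
$X\sma D(C_{N+})\to\Sigma^{-2N}X$, that is, a class
$\gamma\in X_{2N}(C_{N})$.

To identify $\gamma$ over $MU$, restrict along
$\CP^{\infty}\subset C$.  This is a map of filtered $\bE_{2}$ ring
spectra from $MU\sma DC$ to the $MU$-cochains of $\CP^{\infty}$, where
$x$ lifts to $\fil^{1}$.  By naturality in Construction~\ref{cons:U},
the composite
\[
\aU(j)/\fil^{N+1}\aU(j)\to MU\sma D(C_{N+})\to MU\sma D(\CP^{N}_{+})
\]
factors through the class $x^{j}$.  Evaluation on $\beta_{N}$ is
therefore zero on the summands of~\eqref{eq:split} with $j<N$ and the
identity on the summand with $j=N$.  So it agrees with $\gamma$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{main:pseries}}\label{sec:pseries}

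In this section, we show that modulo $I_{n}$ the class $[p](x)$ can be
evaluated on the cycles of Theorem~\ref{thm:cycle}.  Let
\[
M=p^{k+1},\qquad X=X(M-1),\qquad Y=Y(M-1),
\]
with $k$ large, and let $N\leq qp^{k}$.  We lift the coefficient of
$x^{N}$ in $[p](x)$ to $\pi_{2N-2}Y$.

By the Dold-Thom theorem~\cite{DT}, $SP(S^{2})\to C\to SP(S^{3})$ is a
model for the path fibration of $K(\bZ,3)$.  For a space $Z$ over
$SP(S^{3})$, write $\tilde Z$ for the homotopy pullback of $C$ to $Z$;
it fibers over $Z$ with fiber $\CP^{\infty}$.  Let
$\Theta=SP^{q/p}(S^{3})$, a complex of dimension $3q/p\leq q$.  Since
$N/M\leq q/p$, the image of $C_{N}$ in $SP(S^{3})$ lies in $\Theta$.
Theorem~\ref{thm:cycle} then gives a class
$\gamma\in X_{2N}(\tilde\Theta)$ whose image in $MU$-homology is the
class $\beta_{N}$ on the fiber over the basepoint.

The $p$th power of the canonical line bundle $L$ on that fiber does not
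extend over $\tilde\Theta$.  The following lemma moves $\gamma$ to a
space where it does.  Recall that $F$ is the $q$-skeleton of
$H\bF_{p}$.

\begin{lem}\label{lem:section}
There exist a finite based simplicial complex $Z$ over $\Theta$, a
complex line bundle $\xi$ on $\tilde Z$, and a stable map
$s\colon\tilde\Theta_{+}\to F\sma\tilde Z_{+}$ such that:
\begin{enumerate}
\item The class of $Z\to K(\bZ,3)$ is torsion.
\item The bundle $\xi$ restricts to $L^{p}$ on the fibers of
$\tilde Z\to Z$.
\item On the fiber over the basepoint, $s$ is the unit of $F$ smashed
with the inclusion of the fiber over the basepoint of $Z$.
\end{enumerate}
These depend only on $p$ and $n$.
\end{lem}

\begin{proof}
Let $Z'\to\Theta$ be the pullback of the Bockstein fibration
$K(\bZ/p,2)\to K(\bZ,3)$.  The homotopy fiber of the Bockstein is
$K(\bZ,2)$, so we get a map $\tilde Z'\to K(\bZ,2)$.  It classifies a
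line bundle $\xi$, which has degree $p$ on the fibers of
$\tilde Z'\to Z'$ after a choice of sign.

The fibers $Z'_{\theta}$ of $Z'\to\Theta$ are also copies of
$\CP^{\infty}$, and the powers of the fundamental class of
$K(\bZ/p,2)$ restrict to a basis of their mod $p$ cohomology.  These
classes trivialize the parametrized spectrum
$\theta\mapsto H\bF_{p}\sma Z'_{\theta+}$, which therefore has a section
that is the class of a point on each fiber.  Choose a
$(q+1)$-connected map $Z\to Z'$ from a finite complex.  On homotopy
fibers, the map
\[
F\sma Z_{\theta+}\to H\bF_{p}\sma Z'_{\theta+}
\]
is $q$-connected.  Since $\dim\Theta\leq q$, the section lifts to
$\theta\mapsto F\sma Z_{\theta+}$.  Pulling the lift back to
$\tilde\Theta$ and passing to total spectra gives $s$.
\end{proof}

Applying $s$ and the map $X\sma F\to Y$ to $\gamma$, we get a class
$\gamma'\in Y_{2N}(\tilde Z)$.  Let
$f\colon\tilde Z\to\CP^{\infty}$ classify $\xi$.  By the lemma, the
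image of $f_{*}\gamma'$ in $P_{2N}(\CP^{\infty})$ is
$[p]_{*}\beta_{N}$.  We can only evaluate $x$ on classes that come from
$\CP^{M-1}$, so we need the following lemma.

\begin{lem}\label{lem:compress}
For $k$ sufficiently large and all $N\leq qp^{k}$, the image of
$f_{*}\colon Y_{2N}(\tilde Z)\to Y_{2N}(\CP^{\infty})$ is contained in
the image of $Y_{2N}(\CP^{M-1})$.
\end{lem}

\begin{proof}
Let $e(\xi)$ be the Euler class of $\xi$ in twisted $Y$-cohomology,
that is, the section of $Y\sma S^{\xi}$ given by the unit and the zero
section.  The quotient $\CP^{\infty}/\CP^{M-1}$ is the Thom space of
$L^{\oplus M}$, so the composite of $f_{*}$ with the projection to this
quotient factors through cap product with $e(\xi)^{M}$.  It suffices
to show that $e(\xi)^{M}$ vanishes on a subspace that carries
$Y_{2N}(\tilde Z)$.  Call an open set \term{small} if $e(\xi)$
vanishes on it.  On a union of $r$ small open sets, $e(\xi)^{r}=0$.

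By a theorem of Serre~\cite[1.6]{Brauer}, every torsion class in
$H^{3}(Z;\bZ)$ comes from a principal $PU(\rho)$-bundle, and we may
take $\rho$ to be a multiple of $q$.  Then $\tilde Z$ is the associated
bundle with fiber $\bP(\bC^{\rho}\otimes\bC^{\infty})$.  Let
$\bP_{j}$ be the subbundle with fiber
$\bP(\bC^{\rho}\otimes\bC^{j})$, where $j=\lfloor N/\rho\rfloor+1$.
Its inclusion is $(2N+1)$-connected, so it carries
$Y_{2N}(\tilde Z)$.

The squared norms of the $j$ components define a map
$\bP_{j}\to Z\times\Delta^{j-1}$.  Cover the target by sets
$O\times\{t_{l}>0\}$, with $O\subset Z$ open and contractible and
$t_{l}$ a barycentric coordinate.  The preimage of such a set deforms
onto a copy of $\CP^{\rho-1}$ on which $\xi=L^{p}$.  It is therefore
covered by $\rho/q$ open sets that deform onto linear copies of
$\CP^{q-1}$.  These sets are small, because the Thom isomorphism takes
$e(L^{p})$ to
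\[
[p](x)=0\quad\text{in}\quad Y^{2}(\CP^{q-1})\iso P^{2}(\CP^{q-1}).
\]
By covering dimension, our cover of $Z\times\Delta^{j-1}$ has a
refinement consisting of $\dim Z+j$ families of pairwise disjoint open
sets.  Since a disjoint union of small sets is small, $\bP_{j}$ is a
union of at most
\[
(\rho/q)(\dim Z+j)\leq p^{k}+(\rho/q)(\dim Z+1)
\]
small open sets.  The numbers $\rho$ and $\dim Z$ do not depend on $k$,
so this is at most $M=p^{k+1}$ for large $k$.
\end{proof}

Choose a lift of $f_{*}\gamma'$ to $Y_{2N}(\CP^{M-1})$ and evaluate
$x\in X^{2}(\CP^{M-1})$ on it.  The resulting element of $\pi_{2N-2}Y$
maps to $\langle x,[p]_{*}\beta_{N}\rangle\in\pi_{2N-2}P$, which is the
coefficient of $x^{N}$ in $[p](x)$.  This completes the proof of
Theorem~\ref{main:pseries}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{main:nil}}\label{sec:nil}

In this section, we use the elements just constructed to build a finite
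$X(m)$-module that is telescopically a retract of a finite spectrum.
We start with a criterion for this.  Its proof uses vanishing lines in
the way that Hopkins-Smith~\cite{HS} use them to prove the periodicity
theorem.

\begin{defn}
A bounded below spectrum $W$ of finite type is \term{$Q_{n}$-finite} if
$H_{*}W$ is the union of an increasing sequence of finite subcomodules
$N_{w}$ such that $N_{w'}/N_{w}$ is $Q_{n}$-acyclic for all
$w'\geq w\geq w_{0}$, for some $w_{0}$.
\end{defn}

By~\cite[\S4]{HS} (see also~\cite[Ch.~6]{Ravenel-Book}), there is a
finite spectrum $V$ of type $n$ whose Margolis homology vanishes for
$Q_{i}$ with $i<n$ and for $P^{s}_{t}$ with $s<t$ and $s+t\leq n$, and
which has a $v_{n}$ self-map $v$ of degree $(2q-2)\nu$ and Adams
filtration at least $\nu$, for some $\nu>0$.  We fix such a $V$ for
this section and let $T=v^{-1}V$.  For a finite comodule $N$ and a
comodule $N'$ concentrated in degrees $\geq b$, write
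\[
\Ext_{V}^{s,t}(N,N')=\Ext^{s,t}(H_{*}V\otimes N,H_{*}V\otimes N').
\]
The vanishing line theorem of Miller-Wilkerson~\cite{MW} gives the
following two facts.
\begin{enumerate}
\item[(V1)] There is a constant $c$, depending only on $V$, such that
if $N$ is concentrated in degrees $\leq e$, then
$\Ext_{V}^{s,t}(N,N')=0$ for $t-s<(2q-2)s+b-e-c$.
\item[(V2)] If $N$ is $Q_{n}$-acyclic, there are $d>2q-2$ and $c'$
such that $\Ext_{V}^{s,t}(N,N')=0$ for $t-s<ds+b-c'$.
\end{enumerate}
For (V2), note that $H_{*}(DV\sma V)\otimes N^{*}$ is $Q_{n}$-acyclic,
and is acyclic for the other operations listed because it is an
iterated extension of shifts of $H_{*}V$.

\begin{prop}\label{prop:retract}
If $W$ is $Q_{n}$-finite, then $T\sma W$ is a retract of
$T\sma W^{(e)}$ for some finite skeleton $W^{(e)}$.
\end{prop}

\begin{proof}
Use a minimal cell structure, so that $H_{*}W^{(e)}=H_{\leq e}W$.
Choose $b$ greater than $c$ plus the top degree of $N_{w_{0}}$, let
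$Z=W/W^{(b-1)}$, and let $\phi_{e}\colon V\sma W^{(e)}\to V\sma Z$ be
the canonical map.  We claim that for all $g\geq 0$ and all $e$, the
map $v^{l}\phi_{e}$ has Adams filtration at least $l\nu+g$ for $l$
sufficiently large.

This is clear for $g=0$.  Assume it for $g$ and all $e$.  Given $e$,
choose $w\geq w_{0}$ and $e'$ with
$H_{\leq e}W\subset N_{w}\subset H_{\leq e'}W$.  For large $l$, the map
$v^{l}\phi_{e'}$ is represented by a (possibly zero) element of
\[
\Ext_{V}^{s,t}(H_{\leq e'}W,H_{*}Z),\qquad
s=l\nu+g,\quad t-s=(2q-2)l\nu.
\]
Its restriction to $H_{\leq e}W$ represents $v^{l}\phi_{e}$, and the
restriction map factors through $\Ext_{V}^{s,t}(N_{w},H_{*}Z)$.  This
group is zero for large $l$, by (V1) applied to $N_{w_{0}}$ and (V2)
applied to $N_{w}/N_{w_{0}}$.  So $v^{l}\phi_{e}$ has filtration at
least $s+1$, which proves the claim.

Now fix $e$ and take $g$ with $(2q-2)g>e+c-b$.  By (V1), the Adams
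spectral sequence vanishes in stem $(2q-2)l\nu$ in all filtrations
$\geq l\nu+g$, and so $v^{l}\phi_{e}=0$ for large $l$.  Thus
$T\sma W\to T\sma Z$ is a phantom map.  The spectrum $Z$ is again
$Q_{n}$-finite, so the same argument gives $b'>b$ such that
$T\sma Z\to T\sma W/W^{(b'-1)}$ is phantom.  The composite of two
phantom maps is null~\cite{CS}, and so $T\sma W^{(b'-1)}\to T\sma W$
has a section.
\end{proof}

Let $M=p^{k+1}$, $X=X(M-1)$, and $Y=Y(M-1)$, with $k$ large enough for
Theorem~\ref{main:pseries}.  For $1\leq i\leq k$, let
$\alpha_{i}\in\pi_{*}Y$ be a lift of $a_{p^{i}}$, and let
$Y/\alpha_{i}$ be the cofiber of multiplication by $\alpha_{i}$.  Let
$X/(z)$ be the smash product over $X$ of the modules $X/z_{j}$, for
$j\leq M-2$ with $j+1$ not a power of $p$.  We define
\[
W=X/(z)\sma_{X}Y/\alpha_{1}\sma_{X}\dotsb\sma_{X}Y/\alpha_{k}.
\]

\begin{prop}\label{prop:W}
The spectrum $W$ is $Q_{n}$-finite, and $K(n)_{*}W\neq 0$.
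\end{prop}

\begin{proof}
The $MU$-module $MU\sma_{X}W$ is a smash product of cofibers of
elements of $\pi_{*}MU$ that vanish in $\pi_{*}K(n)$.  It therefore has
a unital map to $K(n)$, which proves the second statement.

For the first, write $H=H_{*}X$, so that $H_{*}Y=H\otimes\Lambda$ by
Proposition~\ref{prop:HY}.  Let $d_{i}=2q(p^{i}-1)$, so that
$|\alpha_{i}|=d_{i}+2q-2$.  Let
$\bar b(x)=\sum\bar b_{j}x^{j+1}$ be the inverse of $b(x)$.  The
Hurewicz image of $a_{p^{i}}$ in $k(n)_{*}MU$ is the coefficient of
$x^{qp^{i}}$ in $b(v_{n}\bar b(x)^{q})$, which is congruent to
$v_{n}\bar b_{p^{i}-1}^{\,q}$ modulo $v_{n}^{2}$.  It follows that
$\alpha_{i}$ is zero in $H_{*}Y$, and that any class $\sigma_{i}$ in the
homology of the mapping cone of $\alpha_{i}\colon S^{|\alpha_{i}|}\to Y$
that lifts the top cell satisfies
\begin{equation}\label{eq:Qn}
Q_{n}\sigma_{i}=u_{i}\,\bar b_{p^{i}-1}^{\,q},\qquad u_{i}\in\bF_{p}^{\times}.
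\end{equation}
(Here we use that $H_{*}Y$ embeds in $H_{*}P$, on which $Q_{n}$ is
trivial.)

We can choose $\sigma_{i}$ to be primitive modulo the subcomodule
$H_{\leq d_{i}}\otimes\Lambda$.  The obstruction lies in
\[
\Ext^{1,d_{i}+2q-1}(\bF_{p},(H/H_{\leq d_{i}})\otimes\Lambda).
\]
Since $H$ is even, this group vanishes provided
$\Ext^{1,t}(\bF_{p},\Lambda)=0$ for odd $t<2q-1$.  In degrees below
$2q-1$, $\Lambda$ agrees with $E(\tau_{0},\tau_{1},\dotsc)$, so by
change of rings these are Ext groups over the polynomial part of the
dual Steenrod algebra.  They vanish for $t$ odd.

We now have
\[
H_{*}(Y/\alpha_{i})=(H\otimes\Lambda)\oplus\sigma_{i}(H\otimes\Lambda),
\]
with the coaction on the second summand given by the product formula.
Assign to elements of $H$ weight equal to their degree, to $\Lambda$
weight $0$, and to $\sigma_{i}$ weight $d_{i}$.  By our choice of
$\sigma_{i}$, the coaction does not increase weight.  These comodules
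are free over $H$, and the $z_{j}$ form a regular sequence of
homogeneous primitive elements of $H$ with quotient
\[
\bar H=\bF_{p}[\bar b_{p-1},\dotsc,\bar b_{p^{k}-1}].
\]
The K\"unneth theorem gives an isomorphism of comodules
\[
H_{*}W\iso\bar H\otimes_{H}H_{*}(Y/\alpha_{1})\otimes_{H}\dotsb
\otimes_{H}H_{*}(Y/\alpha_{k}),
\]
and the elements of weight at most $w$ form a finite subcomodule
$N_{w}$.  By~\eqref{eq:Qn}, $Q_{n}$ preserves weight, and it makes
$H_{*}W$ a sum of finitely many copies of the Koszul complex of $\bar H$
on the $q$th powers of its generators.  This complex has finite
homology, so it is acyclic in all large weights.
\end{proof}

We can now prove the following slightly stronger form of
Theorem~\ref{main:nil}.

\begin{thm}\label{thm:nilY}
Let $T'$ be any telescope.  Then $T'$ lies in the thick tensor ideal
generated by $T'\sma X(m)$ for every finite $m$, and in the thick
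subcategory generated by $T'\sma Y(p^{k+1}-1)$ for all sufficiently
large $k$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:retract} and~\ref{prop:W}, $T\sma W$ is a
compact object of the $L^{f}_{n}$-local category.  Its wedge with its
suspension is therefore the localization of a finite
spectrum~\cite{Neeman}, and that spectrum has type exactly $n$.  By the
thick subcategory theorem~\cite{HS}, all telescopes generate the same
thick subcategory, so $T'$ lies in the one generated by $T\sma W$, and
hence in the one generated by $T'\sma W$.  The spectrum $W$ is built by
finitely many cofibers from $Y$, and $Y$ from $X$.  Finally, $X$ is a
retract of $X(m)\sma X$ when $m\leq M-1$, and we may take $k$ as large
as we like.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{main:rings}}\label{sec:rings}

Burklund~\cite{Burklund} shows that there are generalized Moore spectra
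of type $n$ with $\bE_{2}$ structures.  From now on, $V$ denotes one of
these and $T=L^{f}_{n}V$.  Thus $T$ is an $\bE_{2}$ ring spectrum in
which a power of $p$ is zero.  We begin with a consequence of
Theorem~\ref{main:nil}; the argument is a standard one in nilpotent
descent (compare~\cite{Mathew}).

\begin{lem}\label{lem:powers}
Let $R$ be a homotopy commutative ring spectrum, let $B=T\sma R$, and
let $y\in\pi_{*}L_{n}B$ have even degree.  For $r$ sufficiently large,
the image of $y^{p^{r}}$ in $MU_{*}L_{n}B\iso MU_{*}B$ comes from
$\pi_{*}B$.
\end{lem}

\begin{proof}
The image of $y$ is primitive, and so comes from a primitive element
$y'\in X(m)_{*}B$ for some finite $m$.  Let $I$ be the fiber of
$\bS\to X(m)$.  The spectra $Z$ for which $I^{\sma s}\sma Z\to Z$ is
null for some $s$ form a thick tensor ideal containing $X(m)$, and by
Theorem~\ref{main:nil} this ideal contains $B$.  For such an $s$, any
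class on the zero line of the $X(m)$-based Adams spectral sequence for
$B$ that survives to the $(s+1)$st page comes from $\pi_{*}B$.  From
the second page on, this is a spectral sequence of graded commutative
rings killed by a fixed power of $p$.  By the Leibniz rule,
$(y')^{p^{r}}$ survives to any given page when $r$ is large.
\end{proof}

For the rest of the section, $R$ is as in Theorem~\ref{main:rings} and
$B=T\sma R$.  Choose a complex orientation of $E$ for which
$[p](x)\equiv v_{n}x^{q}$ modulo $I_{n}$.  It gives a complex
orientation of $L_{n}B\simeq T\sma L_{K(n)}R$.  Let $M=p^{k+1}$,
$X=X(M-1)$, and $Y=Y(M-1)$, with $k$ large, and let
\[
b_{1},\dotsc,b_{M-2}\in\pi_{*}(L_{n}B\sma X)
\]
be the generators that this orientation determines in
Proposition~\ref{prop:Xm}.  The following lemma solves the \'etale
equation described in the introduction.

\begin{lem}\label{lem:solve}
The image of $b_{p^{k}-1}$ in $MU_{*}(B\sma Y)$ comes from an element
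$c\in\pi_{*}(B\sma Y)$.
\end{lem}

\begin{proof}
We work in the even part $\aK$ of $MU_{*}(B\sma P)$, a commutative
$\bF_{p}$-algebra.  The map $MU_{*}(B\sma Y)\to MU_{*}(B\sma P)$ is
injective, being the base change along a polynomial extension.  Let
$\aK_{0}\subset\aK$ be the image of $\pi_{2*}(B\sma Y)$.  This is a
subring, since $\mu$ lifts the product of $P$.  It contains
$a_{1},\dotsc,a_{p^{k}}$ by Theorem~\ref{main:pseries}.  By
Lemma~\ref{lem:powers} applied to $R\sma X$, it contains
$v_{n}^{-q^{r}}$ and $b_{1}^{q^{r}},\dotsc,b_{M-2}^{q^{r}}$ for large
$r$.

Over $\aK$, the series $b(x)$ is a strict isomorphism from the formal
group law of $E$ to that of $P$.  Since $I_{n}$ is an invariant ideal,
$I_{n}\subset\pi_{*}E$ maps to zero, and we have
\[
b(v_{n}x^{q})=\sum_{i\geq 1}a_{i}\,b(x)^{qi}.
\]
The coefficient of $x^{q}$ gives $v_{n}=a_{1}$, so $\aK_{0}$ contains
$v_{n}^{\pm 1}$.  The coefficient of $x^{q(j+1)}$ gives
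\[
v_{n}^{j+1}b_{j}\in\bF_{p}[a_{1},\dotsc,a_{j+1},b_{1}^{q},\dotsc,b_{j}^{q}].
\]
For $r\geq 1$, let $\aK_{r}$ be the ring generated over $\aK_{0}$ by
the $b_{j}^{q^{r}}$ with $j<p^{k}$.  We have shown that
$b_{j}\in\aK_{1}$ for $j<p^{k}$.  Raising to the power $q^{r}$ shows
that $\aK_{r}\subset\aK_{r+1}$.  Since $\aK_{r}=\aK_{0}$ for large $r$,
we conclude that $b_{p^{k}-1}\in\aK_{0}$.
\end{proof}

\begin{prop}\label{prop:split}
For all sufficiently large $k$, the map
$B\sma Y(p^{k}-1)\to B\sma Y(p^{k+1}-1)$ is the inclusion of a wedge
summand.
\end{prop}

\begin{proof}
Write $X'=X(p^{k}-1)$ and $Y'=Y(p^{k}-1)$, so that $Y=X\sma_{X'}Y'$.
For $c$ as in the previous lemma, let
\[
Q=X/z_{p^{k}}\sma_{X}\dotsb\sma_{X}X/z_{M-2}\sma_{X}(B\sma Y)/c.
\]
We show that the composite $B\sma Y'\to B\sma Y\to Q$ is a weak
equivalence.  Both ends are $T(n)$-local, so by
Theorem~\ref{main:nil} it suffices to check this after smashing with
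$X(m)$ for a single finite $m\geq M$.

Let $B'=X(m)\sma B$, and let $b'_{j}\in\pi_{*}(B'\sma X)$ be the
generators determined by the orientation of $X(m)$.  Then
$\pi_{*}(B'\sma X)$ is polynomial over $\pi_{*}(B'\sma X')$ on
$b'_{p^{k}-1},\dotsc,b'_{M-2}$.  By flatness and induction on the cells
of $Y'$,
\begin{equation}\label{eq:poly}
\pi_{*}(B'\sma Y)\iso
\pi_{*}(B'\sma X)\otimes_{\pi_{*}(B'\sma X')}\pi_{*}(B'\sma Y').
\end{equation}
For $m=\infty$, the orientations from $E$ and from $X(m)$ differ by a
strict change of coordinate, so $b_{p^{k}-1}-b'_{p^{k}-1}$ lies in
$\pi_{*}(B'\sma X')$.  By Lemma~\ref{lem:solve}, for some finite $m$
the image of $c$ in $\pi_{*}(B'\sma Y)$ is then also the image of an
element
\[
c'\in b'_{p^{k}-1}+\pi_{*}(B'\sma X').
\]
For this $m$, the self-map defined by $c$ acts on~\eqref{eq:poly} as
multiplication by $c'$.  Each $z_{j}$ is a unit times $b'_{j}$ plus a
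polynomial in lower generators, so
$c',z_{p^{k}},\dotsc,z_{M-2}$ is another set of polynomial generators
of $\pi_{*}(B'\sma X)$ over $\pi_{*}(B'\sma X')$.  It is therefore a
regular sequence on~\eqref{eq:poly}, and $\pi_{*}(B'\sma Y')$ maps
isomorphically to the quotient, which is $\pi_{*}(X(m)\sma Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:rings}]
Let $\Gamma$ be the fiber of $\bS\to L_{n}\bS$.  By
Proposition~\ref{prop:split}, for large $k$ the group
$\pi_{*}(\Gamma\sma B\sma Y(p^{k+1}-1))$ injects into the colimit over
$k$, which is $\pi_{*}(\Gamma\sma B\sma P)$.  The colimit is zero,
because $P$ is an $MU$-module and $\Gamma\sma T\sma MU\simeq *$.
Theorem~\ref{thm:nilY} now gives $\Gamma\sma T\sma R\simeq *$.  Thus
$T\sma R\to T\sma L_{K(n)}R$ is a weak equivalence, as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{main:galois} and its corollaries}
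\label{sec:galois}

It remains to construct the extensions $S_{U}$.  The extension
$E^{hU}$ is determined by a finite amount of algebraic descent data
over $MU$.  These data are already defined over some $X(m)$, and there
Theorem~\ref{main:nil} makes them effective.

For $m\leq\infty$, let $XP(m)\simeq\bigvee_{i\in\bZ}\Sigma^{2i}X(m)$ be
the $\bE_{2}$ Thom spectrum of $\Omega U(m)\to\bZ\times BU$, and let
$A_{m}=T\sma XP(m)$.  As $J$ runs over the nonempty finite subsets of
$\{0,1,2,\dotsc\}$, the smash powers $A_{m}^{J}$ form a diagram of
$T(n)$-local $\bE_{2}$ ring spectra.  Let $\aD_{m}$ be the category of
finite \'etale $\pi_{0}A_{m}$-algebras equipped with an isomorphism
between their two base changes to $\pi_{0}(A_{m}\sma A_{m})$ satisfying
the cocycle condition.  By finite presentation, $\aD_{\infty}$ is the
filtered colimit of the $\aD_{m}$.

An object of $\aD_{m}$ determines \'etale
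$\pi_{0}A_{m}^{J}$-algebras compatible with base change.  \'Etale
algebras over $\pi_{0}$ of an $\bE_{2}$ ring spectrum lift uniquely to
\'etale maps of $\bE_{2}$ ring spectra, as do maps out of
them~\cite[7.5.0.6, \S7.5.4]{HA}.  So we get a diagram of $\bE_{2}$
ring spectra $N_{J}$, \'etale over $A_{m}^{J}$.  Let $N$ be the homotopy
limit of the $N_{J}$ with $0\notin J$.

\begin{prop}\label{prop:descent}
For finite $m$, the multiplication map $A_{m}\sma N\to N_{\{1\}}$ is a
weak equivalence.
\end{prop}

\begin{proof}
Write $A=A_{m}$, let $I$ be the fiber of $\bS\to A$, and let $N_{(s)}$
be the homotopy limit over $J\subset\{1,\dotsc,s\}$, so that
$N=\holim N_{(s)}$.  For $0\notin J$, flatness shows that the
multiplication maps
\begin{equation}\label{eq:cart}
A\sma N_{J}\to N_{\{0\}\cup J}\leftarrow N_{\{0\}}\sma A^{J}
\end{equation}
are weak equivalences.  They identify the tower $A\sma N_{(s)}$ with
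the tower $N_{\{0\}}\sma(\bS/I^{\sma s})$.  This is pro-constant with
value $N_{\{0\}}$, since $N_{\{0\}}$ is an $A$-module.

The spectra $Z$ for which $Z\sma N_{(s)}$ is pro-constant form a thick
tensor ideal, and by Theorem~\ref{main:nil} it contains $T$.  On
$T(n)$-local spectra, smashing with $T$ is smashing with the finite
spectrum $V$ and commutes with homotopy limits.  So the value of the
tower $T\sma N_{(s)}$ is $T\sma N$.  Smashing with $XP(m)$, we get
$A\sma N\simeq N_{\{0\}}$.  Under this equivalence, the smash product of
$A$ with the map in the statement becomes the right-hand map
in~\eqref{eq:cart} for $J=\{1\}$.  By Theorem~\ref{main:nil} again,
smashing with $A$ detects weak equivalences of $T(n)$-local spectra.
\end{proof}

Increasing $m$ does not change $N$, since the comparison map becomes a
weak equivalence after smashing with the larger $A_{m}$.  We therefore
have a functor from $\aD_{\infty}$ to homotopy commutative $T(n)$-local
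ring spectra.

\begin{proof}[Proof of Theorem~\ref{main:galois}]
Let $G=\bG/U$.  By Landweber exactness, each $A_{\infty}^{J}\sma E$ is
flat over $A_{\infty}^{J}$.  It is faithfully flat, since the formal
group over $\pi_{0}A_{\infty}^{J}$ has height exactly $n$ at every
point.  We have $L_{K(n)}(E\sma E^{hU})\simeq\prod_{G}E$, so by
faithfully flat descent, $A_{\infty}^{J}\sma E^{hU}$ is \'etale over
$A_{\infty}^{J}$ and is a $G$-Galois extension on $\pi_{0}$.  This
defines an object of $\aD_{\infty}$, functorially in the orbit $\bG/U$.
Let $S_{U}$ be the corresponding ring spectrum $N$.

The construction comes with a natural ring map
\[
S_{U}\to\holim_{J}A_{\infty}^{J}\sma E^{hU}\simeq E^{hU}.
\]
The equivalence on the right holds because $V\sma E^{hU}$ is
$L_{n}$-local, and so lies in the thick tensor ideal generated by
$A_{\infty}$.  By Proposition~\ref{prop:descent}, this map becomes a
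weak equivalence after smashing with $A_{\infty}$.  It is therefore a
$K(n)$-localization.

Proposition~\ref{prop:descent} also shows that for large $m$,
$A_{m}\to A_{m}\sma S_{U}$ is a $G$-Galois extension on homotopy
groups.  Since $A_{m}$ detects $T(n)$-equivalences, smashing with
$S_{U}$ detects them as well, and the map
$L_{T(n)}(S_{U}\sma S_{U})\to\prod_{G}S_{U}$ is a weak equivalence.  In
particular, $S_{U}$ is a separable commutative algebra in the
$T(n)$-local homotopy category.  Ramzi~\cite{Ramzi} shows that for a
stable symmetric monoidal $\infty$-category, passage to the homotopy
category is an equivalence on separable commutative algebras.  The
$S_{U}$ thus form a diagram of $\bE_{\infty}$ ring spectra indexed on
the orbits $\bG/U$, and its $K(n)$-localization is the diagram of the
$E^{hU}$.  By Kuhn's Tate vanishing theorem~\cite{Kuhn}, homotopy fixed
points for $G$ commute with $T(n)$-local smash products, so
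\[
A_{m}\sma S_{U}^{hG}\simeq(A_{m}\sma S_{U})^{hG}\simeq A_{m}.
\]
It follows that $L_{T(n)}\bS\simeq S_{U}^{hG}$, and $S_{U}$ is a
faithful $G$-Galois extension.

Finally, let $R=L_{T(n)}\hocolim_{U}S_{U}$.  Then
$L_{K(n)}R\simeq L_{K(n)}\hocolim_{U}E^{hU}\simeq E$, and
Theorem~\ref{main:rings} shows that $R\to E$ is a weak equivalence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:hyper}]
By the Galois property and Tate vanishing,
\[
\Tot(S_{U}^{\sma\bullet+1}\sma Z)\simeq(S_{U}\sma Z)^{h\bG/U}\simeq Z,
\]
so the source is $Z$.  By Theorem~\ref{main:galois}, the target is
$\Tot L_{T(n)}(E^{\sma\bullet+1}\sma Z)$.  The localizations $L_{T(n)}$
and $L_{K(n)}$ agree on $E$-modules, so this is the totalization of the
$K(n)$-local $E$-based Adams resolution of $Z$, which is $L_{K(n)}Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:K}]
The category of $T(n)$-local $R$-modules has the compact generator
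$R\sma V$, so $K^{(n)}(R)\simeq K(R\sma DV\sma V)$.  By
Theorem~\ref{main:galois}, the maps
\[
\hocolim_{U}S_{U}\to\hocolim_{U}E^{hU}\to E
\]
become weak equivalences after smashing with $DV\sma V$.  Since
$K$-theory commutes with filtered colimits, this proves the first
statement.  The composite of these maps is a $T(n)$-equivalence between
$T(n+1)$-acyclic ring spectra.  The purity theorem~\cite{LMMT,CMNN}
states that a $(T(n)\vee T(n+1))$-equivalence of $\bE_{1}$ ring spectra
induces a $T(n+1)$-equivalence on $K$-theory, and this proves the
second.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
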